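\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Rot}{\mathrm{Rot}}

\begin{document}
\title[Approximation by flows with a prescribed surface of section]{Every Reeb flow on the tight three-sphere is close to one with a disk-like global surface of section}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Global surfaces of section, Reeb flows, open books}

\begin{abstract}
We show that a contact form on a closed three-manifold can be approximated by contact forms adapted to any prescribed supporting open book, up to isotopy. The approximation is uniform, and holds in every H\"older norm $C^\alpha$ with $\alpha<1$. In particular, every star-shaped hypersurface in $\R^4$ is a limit of star-shaped hypersurfaces with a disk-like global surface of section. Without a perturbation, even the genus of a global surface of section cannot be bounded on the tight three-sphere.
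\end{abstract}
\maketitle

\section{Introduction}
In this note we prove that disk-like global surfaces of section exist for a dense set of contact forms on the tight three-sphere.
Hofer, Wysocki and Zehnder, \cite{HWZ}, found such a disk for every dynamically convex form. It reduces the flow to an area-preserving disk map, to which results such as those of Franks, \cite{F}, apply. It also carries information on symplectic capacities, see Edtmair, \cite{E}. Hryniewicz and Salom\~ao, \cite{HS}, replaced convexity by linking conditions, and it was natural to ask whether any condition is needed at all.

Van Koert, \cite{vK}, showed that some Reeb flows on the tight three-sphere have no such disk. Kim, Kim and van Koert, \cite{KKvK}, then found flows whose sections need many boundary components, and showed that this survives $C^{4+\epsilon}$-small perturbations. In the positive direction, a $C^\infty$-generic Reeb flow has a Birkhoff section, by Contreras and Mazzucchelli, \cite{CM}, and Colin, Dehornoy, Hryniewicz and Rechtman, \cite{CDHR}. These theorems do not control the topology of the section. Giroux, \cite{Gi}, does control it, since every supporting open book is adapted to some contact form, but that form may be far from a given one. We show that the form and the open book can be prescribed together.

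\begin{theorem}\label{thm:main}
Let $(M,\xi)$ be a closed contact three-manifold, $\lambda$ a contact form for $\xi$, and $\mathcal B$ an open book supporting $\xi$. For all $\epsilon>0$ and $0\le\alpha<1$ there is a smooth function $f$ with $\|f\|_{C^\alpha}<\epsilon$ such that $e^f\lambda$ is adapted to an open book isotopic to $\mathcal B$. The pages of this open book are global surfaces of section for the Reeb flow of $e^f\lambda$, with bounded return time.
\end{theorem}

\begin{corollary}\label{cor:disk}
For $0\le\alpha<1$, the contact forms on the tight three-sphere that have a disk-like global surface of section are $C^\alpha$-dense. Equivalently, every star-shaped hypersurface in $\R^4$ acquires a disk-like global surface of section after an arbitrarily $C^\alpha$-small radial perturbation.
\end{corollary}

The volume and all symplectic capacities of star-shaped domains are continuous under such perturbations. So no obstruction to a disk-like section can be read off from them, and a non-strict inequality between them holds for all star-shaped domains in $\R^4$ as soon as it holds for those described by a disk map. In the same way, Theorem~\ref{thm:main} and \cite{Et} show that genus zero sections exist for a $C^\alpha$-dense set of forms defining any overtwisted contact structure.

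By \cite{KKvK}, Theorem~\ref{thm:main} fails in the $C^\infty$-topology. Our second result shows how much the perturbation can change. The examples of \cite{vK} have planar sections, so they leave the genus open.

\begin{theorem}\label{thm:genus}
For every $g$ there is a Reeb flow on the tight three-sphere all of whose global surfaces of section have genus at least $g$.
\end{theorem}

To prove Theorem~\ref{thm:main} we move the binding. Suppose that a disk transverse to the flow touches the binding at a boundary point. A small Hamiltonian plug makes the binding spiral $k$ times around the edge of this disk. This preserves the isotopy class of the binding, and every orbit through the disk gains $k$ turns around it. However, the plug drags the orbits near the edge along with the binding, and these gain nothing. It is therefore not enough to intercept all badly linked orbits by disks. We first modify the angle function of the open book by a sawtooth, so that it fails to increase along the flow only in thin layers. We then cover these layers by disks that overlap like shingles, and along whose edges the modified angle increases.

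Plugs of Hamiltonian type were used on Reeb flows by Abbondandolo, Bramham, Hryniewicz and Salom\~ao, \cite{ABHS}. Approximating a contact form by a closed form outside a small set is also the idea behind the open books of Giroux and Mohsen, \cite{Gi}, whose pages are not prescribed. The last step is the averaging argument of Schwartzman and Fried, \cite{S,Fr}.

Section~\ref{sec:setup} contains the definitions and the plug, and Section~\ref{sec:proof} the proofs of the theorems. The appendix puts a general open book in a convenient position. It is not needed for Corollary~\ref{cor:disk}.

\section{Setup}\label{sec:setup}
Throughout, $(M,\xi)$ is a closed, connected, cooriented contact three-manifold, and $\lambda$ is a smooth contact form for $\xi$ with Reeb field $R$ and flow $\Fl_t$. We put $S^1=\R/2\pi\Z$.

\begin{definition}\label{def:gss}
A {\bf global surface of section} is a compact, connected, embedded surface $S$ such that $\partial S$ consists of periodic orbits, $R$ is transverse to the interior of $S$, and every other orbit meets $S$ in forward and in backward time.
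\end{definition}

An open book is a pair $(B,\theta)$, where $B$ is a link and $\theta:M\setminus B\to S^1$ is a fibration that equals the angular coordinate in a tubular neighborhood of $B$. We say that $\lambda$ is {\bf adapted} to $(B,\theta)$ if $B$ consists of periodic orbits, oriented as the boundary of the pages, and $R(\theta)\ge c$ for some constant $c>0$. The pages are then global surfaces of section with return time at most $2\pi/c$. It suffices to check this condition on average.

\begin{lemma}\label{lem:average}
Let $(B,\theta)$ be an open book whose oriented binding consists of periodic orbits, and let $\theta_1=\theta+u$ with $u\in C^\infty(M)$. Suppose that $F=R(\theta_1)$ extends smoothly to $M$, and that $\int_0^TF\circ\Fl_t\,dt\ge1$ on $M\setminus B$ for some $T>0$. Then $\lambda$ is adapted to an open book isotopic to $(B,\theta)$.
\end{lemma}
\begin{proof}
Put
\[
\bar\theta=\theta_1+\frac1T\int_0^T\!\!\int_0^tF\circ\Fl_{t'}\,dt'\,dt .
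\]
Then $R(\bar\theta)=\frac1T\int_0^TF\circ\Fl_t\,dt\ge1/T$, and $\bar\theta=\theta+v$ with $v\in C^\infty(M)$. If $\zeta$ is a normal coordinate near $B$ with $\theta=\arg\zeta$, then $e^{iv}\zeta$ is a normal coordinate with argument $\bar\theta$. So $(B,\bar\theta)$ is an open book, and $\lambda$ is adapted to it. The two open books define homotopic fibrations of the exterior of $B$. Homotopic fibrations of a compact oriented three-manifold over the circle are isotopic, see \cite{W,LB}.
\end{proof}

We call a family of functions $f_\delta$ {\bf negligible} if $\|f_\delta\|_{C^0}=O(\delta)$ and $\|f_\delta\|_{C^1}=O(1)$ as $\delta\to0$. By interpolation, $\|f_\delta\|_{C^\alpha}\to0$ for every $\alpha<1$.

\subsection{Coordinates around the binding}
On the open solid torus $S^1\times\{|\zeta|<1\}$ we use the coordinate $\varphi\in S^1$ together with $\mu=1-|\zeta|^2\in(0,1]$ and $\theta=\arg\zeta$. The core is $\{\mu=1\}$. Consider the contact form
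\[
\lambda_*=(1-\mu)\,d\theta+\mu\,d\varphi .
\]

\begin{lemma}\label{lem:position}
Given $\lambda$ and a supporting open book $\mathcal B$, there are an open book $(B,\theta)$ isotopic to $\mathcal B$ and a compact set $\Gamma\subset M\setminus B$ with the following properties.
\begin{enumerate}
\item $M\setminus\Gamma$ is a disjoint union of such solid tori. Their cores form $B$, their coordinate $\theta$ is the projection of the open book, and $\lambda=e^h\lambda_*$ on them for some function $h$.
\item $R(\theta)>0$ on $\Gamma$.
\end{enumerate}
\end{lemma}
For the open book with disk pages on $S^3\subset\C^2$, take $\mu=|z_1|^2$, $\varphi=\arg z_1$, $\theta=\arg z_2$ and $\Gamma=\{z_1=0\}$. Property (2) holds because $d\theta$ is a positive multiple of $\lambda$ at the points of $\Gamma$. The general case is proved in the appendix.

We say that $\lambda$ is {\bf standard near $B$} if $h=h_0(\varphi)$ in a neighborhood of $B$. There we then have
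\begin{equation}\label{eq:reeb}
R=e^{-h_0}\bigl(\partial_\theta+\partial_\varphi+(1-\mu)h_0'\,\partial_\mu\bigr).
\end{equation}
So $B$ consists of periodic orbits, the flow near $B$ commutes with rotation in $\theta$, and $R(\theta)=R(\varphi)=e^{-h_0}$ is smooth and positive.

\begin{lemma}\label{lem:standard}
There is a negligible family $f_\delta$, supported near $B$, such that $e^{f_\delta}\lambda$ is standard near $B$.
\end{lemma}
\begin{proof}
Let $h_0=h|_B$ and let $\chi_0$ be a cutoff function that equals $1$ near $0$. As $h_0-h=O(|\zeta|)$, the family $f_\delta=\chi_0(|\zeta|/\delta)(h_0-h)$ is negligible.
\end{proof}

\subsection{Shingles and the spiral plug}
Assume now that $\lambda$ is standard near $B$. Fix $\theta_1=\theta+u$, where $u$ is a real function with compact support in $M\setminus B$, and put $\eta=d\theta_1$.

\begin{definition}\label{def:shingle}
A {\bf shingle} is a smoothly embedded closed disk $E$ with the following properties.
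\begin{enumerate}
\item[(i)] $E$ is transverse to $R$. We orient it by $d\lambda$.
\item[(ii)] $E$ meets $B$ in a single point $b$, which lies on $\partial E$. Near $b$, the disk $E$ lies in a slice $\{\varphi=\mathrm{const}\}$ and coincides with a round disk in the coordinate $\zeta$.
\item[(iii)] We have $\lambda\ge0$ along the oriented curve $\partial E$, and $\eta>0$ along $\partial E\setminus\{b\}$.
\end{enumerate}
\end{definition}

Enlarge a shingle $E$ slightly to an open disk $U$ that is transverse to $R$, meets $B$ only in $b$, and lies in the slice near $b$. For small $l>0$ the flow gives an embedded box $W=U\times[0,l]$ on which $\lambda=dz+\beta$, with $\beta=\lambda|_U$.

Foliate a neighborhood of $\partial E$ in $U$ by circles, one of which is $\partial E$, and which are concentric round arcs near $b$. Choose action-angle coordinates $(a,\vartheta)$ for this foliation, so that $d\beta=da\wedge d\vartheta$, $\partial E=\{a=0\}$, and $a<0$ inside $E$. For small $\delta$,
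\begin{equation}\label{eq:outer}
\eta(\partial_\vartheta)>0\quad\text{on }\{0<a\le\delta\}.
\end{equation}
Indeed, near $b$ we have $\eta=d\arg\zeta$, and these arcs lie on round circles that enclose the origin. Away from $b$ we use (iii).

The interior of $E$ is simply connected and misses $B$, so $\eta$ has a primitive there. By (ii) this primitive is bounded. Let $C_0$ be its oscillation.

\begin{lemma}\label{lem:plug}
Fix an integer $k\ge1$. For all small $\delta>0$ there are a contact form $\lambda'$, equal to $\lambda$ outside $W$, and diffeomorphisms $\Phi,\Psi$, supported in $W$ and isotopic to the identity, with the following properties. We write $R'$ for the Reeb field of $\lambda'$, and $\theta'=\theta_1\circ\Phi^{-1}$.
\begin{enumerate}
\item $\Psi^*\lambda'=e^{f_\delta}\lambda$ for a negligible family $f_\delta$.
\item The oriented link $\Phi(B)$ consists of periodic orbits of $R'$, and $R'(\theta')$ extends smoothly over it.
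\item We have $dz(R')>0$ on $W$. The orbit entering at $(p,0)$ leaves at a point $(q,l)$, and $q=p$ unless $p$ lies in the collar $\{|a|\le\delta\}$.
\item For $p\ne b$, the increment of $\theta'$ along this passage is $D(p)+\int_{\{q\}\times[0,l]}\eta$. Here $D(p)\ge0$ if $p\notin E$, and $D(p)\ge2\pi k-C_0$ if $p\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a non-increasing function $g_0$ that vanishes on $[1,\infty)$, is constant on $(-\infty,-1]$, and has $g_0'=-2\pi k$ near $0$. Put $g=\delta g_0(a/\delta)$ on the collar, and extend $g$ to $U$ by constants. Let $\chi:[0,l]\to[0,1]$ be non-decreasing, equal to $0$ near $0$ and to $1$ near $l$. Define
\[
H=\chi'(z)\,g,\qquad \lambda_s=\lambda+sH\,dz\quad(0\le s\le1),\qquad \lambda'=\lambda_1 .
\]
The kernel of $d\lambda_s$ is spanned by $\partial_z+sX$, where $X=-\chi'(z)g_0'(a/\delta)\,\partial_\vartheta$. This is a bounded, non-negative multiple of $\partial_\vartheta$, supported over the collar. By (iii), $\beta(\partial_\vartheta)\ge-O(\delta)$ on the collar. Hence for small $\delta$
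\[
\lambda_s(\partial_z+sX)=1+sH+s\beta(X)\ge\tfrac12 .
\]
So all $\lambda_s$ are contact forms, and (3) follows.

For (1) we use the proof of Gray's theorem. Let $\Psi_s$ be the flow of the vector field $Y_s\in\ker\lambda_s$ given by
\[
\iota_{Y_s}d\lambda_s=\kappa_s\lambda_s-H\,dz,\qquad \kappa_s=\frac{H}{1+sH+s\beta(X)} .
\]
Then $\Psi_1^*\lambda'=e^{f_\delta}\lambda$ with $f_\delta=\int_0^1\kappa_s\circ\Psi_s\,ds$. Both $\kappa_s$ and $Y_s$ are products of $H$ with a smooth function of $s$, the point, $H$ and $dH$. We have $H=O(\delta)$, $\nabla H=O(1)$ and $\nabla^2H=O(1/\delta)$. So $\kappa_s$ and $Y_s$ are $O(\delta)$ with bounded first derivatives. By Gronwall's inequality the derivatives of $\Psi_s$ are bounded, and $f_\delta$ is negligible. We take $\Psi=\Psi_1$.

The orbits of $R'$ in $W$ are the curves $z\mapsto(P_z(p),z)$, where $P_z$ is the isotopy of $U$ generated by $X$. Near $\partial E$ the map $P_z$ adds $2\pi k\chi(z)$ to $\vartheta$. In particular $P_l$ is the identity near $b$, and the derivative of $P_z$ at $b$ makes $k$ turns with respect to a trivialization of $TU$. Let $\Rot_t$ denote rotation of $\zeta$ about $b$ by the angle $t$. Then
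\[
z\longmapsto P_z\circ\Rot_{-2\pi k\chi(z)}
\]
is a loop of embeddings of a small disk around $b$ into $U$. Its derivative at $b$ makes no turn, so the loop is contractible. By isotopy extension it extends to a contractible loop $Q_z$ of compactly supported diffeomorphisms of $U$, equal to the identity for $z$ near $0$ and $l$. Put $\Phi(p,z)=(Q_z(p),z)$.

The map $\Phi^{-1}$ sends the orbit through $(p,0)$ to the curve $(\gamma_p(z),z)$ with $\gamma_p(z)=Q_z^{-1}P_z(p)$. For $p$ near $b$ we have $\gamma_p(z)=\Rot_{2\pi k\chi(z)}(p)$. So $\Phi(B)$ consists of orbits. Near $\Phi(B)$, the derivative of $\theta'$ along $\partial_z+X$ is $2\pi k\chi'+R(\theta)\circ\Phi^{-1}$, because $\Rot$ commutes with the flow of $R$. This function is smooth by \eqref{eq:reeb}, which proves (2).

Since $\eta$ is closed on $(U\setminus\{b\})\times[0,l]$, the formula in (4) holds with $D(p)=\int_{\gamma_p}\eta$, the integral being taken in $U\times\{0\}$. For $p\notin\partial E$, the path $d_p(z)=P_z(p)$ also runs from $p$ to $q$ in $U\setminus\{b\}$. The winding number of the loop $\gamma_p\,d_p^{-1}$ around $b$ is locally constant on $U\setminus\partial E$. It vanishes near $\partial U$, where both paths are constant. If $p$ is close to $b$ and inside $E$, then $\gamma_p$ winds $k$ times around $b$, while $d_p$ is a loop in the interior of $E$. Therefore
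\[
D(p)=\int_{d_p}\eta\quad\text{for }p\notin E,\qquad
D(p)=\int_{d_p}\eta+2\pi k\quad\text{for }p\in E\setminus\partial E .
\]
The first integral is non-negative by \eqref{eq:outer}, and the second is at least $-C_0$. The bound on $\partial E\setminus\{b\}$ follows by continuity.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that there are pairwise disjoint shingles $E_1,\dots,E_N$, a compact set $A\subset M\setminus B$, and constants $c,\tau>0$ such that
\begin{enumerate}
\item $\eta(R)\ge c$ on $M\setminus(A\cup B)$;
\item for each $x\in A$, the segment $\Fl_{[0,\tau]}(x)$ meets some $E_j$ and misses all edges $\partial E_j$.
\end{enumerate}
Then there is a negligible family $f_\delta$ such that $e^{f_\delta}\lambda$ is adapted to an open book isotopic to $(B,\theta)$.
\end{proposition}
\begin{proof}
The function $\eta(R)$ extends smoothly to $M$. Let $C_1$ bound its absolute value, and let $C_0$ work for all the shingles. Choose $k$ with
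\[
2\pi k-C_0\ge(c+C_1)\tau .
\]
Choose disjoint boxes over the $E_j$. Take $\delta$ so small that the collars miss the compact set $\Fl_{[0,\tau]}(A)$, and apply Lemma~\ref{lem:plug} in all boxes. We denote the combined result by $\lambda'$, $\Phi$, $\Psi$ and $\theta'$.

Consider a segment of an $R'$-orbit outside $\Phi(B)$. Replace each complete passage through a box by a jump from $(p,0)$ to $(q,0)$, followed by the segment $\{q\}\times[0,l]$. Discard incomplete passages at the two ends. We obtain a chain of $R$-orbit segments whose jumps all start in the collars. Let $T$ be its total duration, and let $n$ be the number of passages with $p\in\bigcup E_j$.

Whenever the chain is in $A$, it does not jump during the next $\tau$ units of time, and by (2) it meets a shingle in that time. So it spends time at most $(n+1)\tau$ in $A$. By Lemma~\ref{lem:plug}(4), the increment of $\theta'$ along the $R'$-orbit is at least
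\[
cT-(c+C_1)(n+1)\tau+n(2\pi k-C_0)-C_2\ \ge\ cT-C_3 ,
\]
where $C_2$ and $C_3$ do not depend on the segment. The duration of the $R'$-segment is bounded by a constant times $T+1$. Hence Lemma~\ref{lem:average} applies to $\lambda'$, the open book $(\Phi(B),\theta\circ\Phi^{-1})$ and the function $\theta'$. Pulling back by $\Psi$ completes the proof.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}
We start with Theorem~\ref{thm:main}. Take $(B,\theta)$ and $\Gamma$ from Lemma~\ref{lem:position}. By Lemma~\ref{lem:standard} we may assume that $\lambda$ is standard near $B$. It remains to find $\theta_1$, the set $A$ and the shingles for Proposition~\ref{prop:criterion}. We do this in each solid torus of $M\setminus\Gamma$ separately.

Put $s=\varphi-\theta$, so that $\lambda_*=d\theta+\mu\,ds$. The set $\{R(\theta)\le0\}$ is compact and misses $\Gamma$. So we can choose
\[
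0<\mu_0<\mu_1<\dots<\mu_5<1
\]
such that $R(\theta)>0$ where $\mu\le\mu_2$, and \eqref{eq:reeb} holds where $\mu\ge\mu_3$. Choose smooth functions $m$ and $\nu$ of $\mu$ as follows.
\begin{itemize}
\item $0\le m\le\mu$, the support of $m$ lies in $[\mu_1,\mu_4]$, and $m=\mu$ on $[\mu_2,\mu_3]$.
\item $\mu\le\nu\le1$, with $\nu=\mu$ on $(0,\mu_4]$, $\nu'>0$ on $(0,\mu_5)$, and $\nu=1$ on $[\mu_5,1]$.
\end{itemize}
The form $d\theta+m\,ds$ is a convex combination of $d\theta$ and $\lambda_*$, and it equals $\lambda_*$ wherever $R(\theta)\le0$. The form $d\theta+\nu\,ds$ is a convex combination of $\lambda_*$ and $d\varphi$, and it equals $\lambda_*$ wherever $R(\varphi)\le0$. So there is $c_0>0$ with
\begin{equation}\label{eq:positive}
R(\theta)+mR(s)\ge c_0\quad\text{on }M\setminus B,\qquad
R(\theta)+\nu R(s)\ge c_0\quad\text{on }\{\mu_0\le\mu<1\}.
\end{equation}
Choose an integer $n\ge4$ so large that $w=2\pi/n$ satisfies
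\begin{equation}\label{eq:small}
w\,|R(m)|\le c_0,\qquad w\,|R(\nu)|\le c_0\quad\text{on }\{\mu\ge\mu_0\}.
\end{equation}

\medskip\noindent{\bf The sawtooth.}
Let $\sigma$ be a smooth $w$-periodic function with $|\sigma|\le w/2$ and $\sigma(s)=s-w/2$ for $w/8\le s\le7w/8$. Put
\[
\theta_1=\theta+m(\mu)\sigma(s),\qquad
A=\{\mu_1\le\mu\le\mu_4,\ \operatorname{dist}(s,w\Z)\le w/8\}.
\]
Outside $A$ we have $m=0$ or $\sigma'=1$, so there $\eta=d\theta+m\,ds+\sigma\,dm$. By \eqref{eq:positive} and \eqref{eq:small}, $\eta(R)\ge c_0/2$ outside $A\cup B$. This is the first condition of Proposition~\ref{prop:criterion}.

\medskip\noindent{\bf The shingles.}
Choose $\ell_0\in(w/4,w/2)$ so close to $w/2$ that $e=w/2-\ell_0$ satisfies $e\max|m'|<\ell_0$. Note that $\sigma(\mp\ell_0)=\pm e$. Choose a smooth function $\ell:[\mu_0,1)\to(0,\pi/2)$ with
\[
\ell=\ell_0\ \text{ on }[\mu_0,\mu_4],\qquad \ell'>0\ \text{ on }(\mu_4,1),\qquad \ell(\mu_5)<w/2,
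\]
and with $\ell=\arccos(|\zeta|/r_0)$ near $\mu=1$ for some $r_0>0$. For $j\in\Z/n\Z$ and $t\in S^1$, let $E_{j,t}$ be the closure of the surface parametrized by $(\mu,y)$ through
\[
s=jw+y,\qquad \theta=t-\nu(\mu)y,\qquad \mu_0\le\mu<1,\quad|y|\le\ell(\mu).
\]
On this surface $\varphi=t+jw+(1-\nu)y$. So the part with $\mu\ge\mu_5$ lies in the slice $\{\varphi=t+jw\}$. By the choice of $\ell$ it ends in a round disk with the origin on its boundary. Thus $E_{j,t}$ is a disk with two corners at $\mu=\mu_0$, and it satisfies (ii) of Definition~\ref{def:shingle}.

The disk lies in a level set of $u_j=\theta+\nu y$, where $y=s-jw$. We have $du_j=d\theta+\nu\,ds+y\,d\nu$, and $|y|<w/2$ wherever $d\nu\ne0$. So \eqref{eq:positive} and \eqref{eq:small} give
\begin{equation}\label{eq:u}
R(u_j)\ge c_0/2
\end{equation}
along the disk, and on $\{\mu_0\le\mu<1,\ |y|<w/2\}$. This proves (i). The Reeb field $\partial_\theta+\partial_\varphi$ of $\lambda_*$ also increases $u_j$. Hence the disk is oriented by $d\lambda_*=d\mu\wedge dy$.

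Its oriented boundary therefore runs along the side $y=-\ell(\mu)$ with $\mu$ increasing, back along the side $y=\ell(\mu)$ with $\mu$ decreasing, and then along the tip $\mu=\mu_0$ with $y$ decreasing. On both sides we find
\[
d\theta=(\nu\ell)'\,|d\mu|,\qquad \lambda_*=\bigl(\nu'\ell+(\nu-\mu)\ell'\bigr)|d\mu| .
\]
The first is positive and the second is non-negative. Outside the support of $m$ we have $\eta=d\theta$. On the support of $m$ we have $\nu=\mu$ and $\ell=\ell_0$, so on both sides
\[
\eta=(\ell_0+e\,m')\,|d\mu|>0 .
\]
Finally, where $\mu<\mu_1$ the two forms restrict to the disk as
\[
\lambda_*=-y\,d\mu,\qquad\eta=-y\,d\mu-\mu\,dy .
\]
So $\lambda_*=0$ and $\eta>0$ along the tip. Round the two corners within $\{\mu<(\mu_0+\mu_1)/2\}$ by convex arcs. Along these arcs $-y\,d\mu$ and $-dy$ are non-negative and do not vanish together. So (iii) holds, and $E_{j,t}$ is now a shingle.

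\medskip\noindent{\bf Covering the layers.}
The open set
\[
O=\{(\mu_0+\mu_1)/2<\mu<\mu_5,\ \operatorname{dist}(s,w\Z)<w/4\}
\]
contains $A$, and it misses the edges of all $E_{j,t}$. Choose $\tau>0$ with $\Fl_{[0,\tau]}(A)\subset O$. For each $j$, choose a finite set $T_j\subset S^1$ that meets every arc of length $c_0\tau/2$. We do this in such a way that the numbers $t+jw$, for $j\in\Z/n\Z$ and $t\in T_j$, are pairwise distinct in $S^1$.

The shingles $E_{j,t}$ with $t\in T_j$ are pairwise disjoint. Indeed, where $\mu\ge\mu_5$ they lie in distinct slices. Where $\mu\le\mu_5$ we have $|y|<w/2$, so a point determines $j$, and then $t=u_j$.

Let $x\in A$. The segment $\Fl_{[0,\tau]}(x)$ stays in one component $\{|s-jw|<w/4\}$ of $O$, so it misses all edges. By \eqref{eq:u}, the function $u_j$ increases by at least $c_0\tau/2$ along it. Hence it meets $E_{j,t}$ for some $t\in T_j$. This is the second condition of Proposition~\ref{prop:criterion}.

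We have applied two negligible perturbations in succession, and each can be made as small as we like in $C^\alpha$. This proves Theorem~\ref{thm:main}. Corollary~\ref{cor:disk} is the case of the open book with disk pages.

\begin{remark}
Up to the diffeomorphism $\Psi$, the direction of the flow changes only near $B$ and over the collars of the shingles. This is a set of arbitrarily small volume. The change of direction on that set is large, so the method does not give $C^1$-approximation. We do not know whether Corollary~\ref{cor:disk} holds in the $C^1$-topology, or whether Theorem~\ref{thm:main} holds in higher dimensions.
\end{remark}

\subsection{Flows whose sections have large genus}
We now prove Theorem~\ref{thm:genus}. Surfaces of section for Seifert fibrations were studied by Albach and Geiges, \cite{AG}. We modify such a flow near one fiber.

Let $g\ge1$, $p=2g+1$ and $q=2p+1$. Start with the ellipsoid form on $S^3$ whose Reeb flow is $(e^{ipt}z_1,e^{iqt}z_2)$. It has two exceptional orbits, of orders $p$ and $q$, and the other orbits are $(p,q)$-torus knots. Near one regular orbit we can write the form as $d\varphi+r^2d\theta$, for $r\le r_0$. Multiply it by a positive function $k(r)$ that is constant near $0$, equals $1$ near $r_0$, and has $(r^2k)'(r_1)=0$ for some $r_1\in(0,r_0)$. The new Reeb field is a positive multiple of $(r^2k)'\partial_\varphi-k'\partial_\theta$. So the meridians of the torus $\{r=r_1\}$ are periodic orbits.

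Let $S$ be a global surface of section. Choose $r_2$ close to $r_0$ such that the torus $\{r=r_2\}$ misses $\partial S$. It splits $S^3$ into the invariant solid torus $V=\{r\le r_2\}$ and a torus knot exterior $X$, on which the flow is the Seifert flow. Put $S_V=S\cap V$ and $S_X=S\cap X$. Let $n_V\ge1$ be the number of circles in which they meet.

We claim that if $V$ contains a component of $\partial S$, then $S_V$ is connected, and likewise for $X$. The connected set $V\setminus\partial S$ is the suspension of the return map, so this map permutes the components of $S_V$ cyclically. Their number therefore divides the intersection number of $S$ with every loop in $V\setminus\partial S$. A meridian of a boundary orbit has intersection number $\pm1$, and the claim follows.

The solid torus $V$ does contain a component of $\partial S$. Otherwise a meridional orbit, which is null-homologous in $V$, would have intersection number zero with $S$. So $S_V$ is connected.

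If $X$ contains no component of $\partial S$, then each component of $S_X$ is a fiber of the torus knot exterior. Its genus is $(p-1)(q-1)/2\ge g$.

Otherwise $S_X$ is connected too. The regular orbits in $X\setminus\partial S$ all meet $S$ in the same number $d\ge1$ of points. Consider the exceptional orbit of order $q$. If it is not in $\partial S$, then $q$ divides $d$. If it is, then $S$ meets a small invariant torus around it in a longitude, so $d\equiv\pm p\pmod q$. In both cases $d\ge p$.

Cap off all boundary circles of $S_X$ with disks. The Seifert projection makes the result a branched cover of $S^2$ of degree $d$. The point corresponding to $V$ has $n_V$ preimages. The points corresponding to the exceptional orbits have $n_p\in\{1,d/p\}$ and $n_q\in\{1,d/q\}$ preimages, and both numbers are at most $d/p$. The Riemann--Hurwitz formula gives
\[
2\,\mathrm{genus}(S_X)-2\ \ge\ -2d+(d-n_p)+(d-n_q)+(d-n_V).
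\]
Since $S_X$ and $S_V$ are connected, $\mathrm{genus}(S)\ge\mathrm{genus}(S_X)+n_V-1$. We conclude that
\[
2\,\mathrm{genus}(S)\ \ge\ d-n_p-n_q+n_V\ \ge\ d\,(1-2/p)+1\ \ge\ p-1=2g .
\]
This proves Theorem~\ref{thm:genus}.

\begin{remark}
This argument uses that $S$ is embedded along its boundary, as in Definition~\ref{def:gss}. It gives no bound for Birkhoff sections whose boundary covers an exceptional orbit several times.
\end{remark}

\section{Appendix: putting the open book in position}
We prove Lemma~\ref{lem:position}. Let $\beta$ be a Liouville form on a surface, with Liouville field $Z$. Then
\begin{equation}\label{eq:conformal}
d(e^h\beta)=e^h\bigl(1+Z(h)\bigr)d\beta .
\end{equation}
So a conformal factor preserves transversality of the Reeb field to a page wherever $Z$ is slow. We will make $Z$ slow on the skeleta of most pages, and the conformal factor constant on the skeleta of the others. The {\bf skeleton} is the set of points whose forward trajectory stays in a compact set.

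\subsection{A model for the page}
Build the page from disks and strips, thickening a graph $G$. On the disks, let $Z$ be the radial field. Along an edge $\{y=0\}$, $0\le x\le L$, take
\[
\beta=v(x)\,dy-\bigl(1-v'(x)\bigr)y\,dx,\qquad Z=v(x)\,\partial_x+\bigl(1-v'(x)\bigr)y\,\partial_y .
\]
Here $v'<1$, with $v=x/2$ and $v=(x-L)/2$ in the disks at the two ends. Let $\Sigma$ be the completion of this surface. Its skeleton is $G$, and on its ends $\beta=\rho\,d\varphi$ with $\varphi\in S^1$.

\begin{lemma}\label{lem:slow}
For every $\epsilon>0$ there is an arbitrarily $C^0$-small function $S$, supported near $G$ and vanishing on $G$, with the following properties. For each $\kappa\in[0,1]$, the Liouville field of $\beta+\kappa\,dS$ has skeleton $G$ and is tangent to the edges. For $\kappa=1$ it has length at most $\epsilon$ on $G$.
\end{lemma}
\begin{proof}
On each edge choose $v_1$ with $v_1'<1$ and $|v_1|\le\epsilon$, equal to $v$ near the ends. A smoothed truncation of $v$ will do. Put
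\[
S=(v_1-v)(x)\,y\,\chi_0(y/\delta),
\]
where $\chi_0:\R\to[0,1]$ is supported in $(-1,1)$ and equals $1$ near $0$. For small $\delta$ these functions are supported in disjoint thin rectangles around segments of the edges.

On an edge, the new Liouville field is $(v+\kappa(v_1-v))\partial_x$. Its $y$-component in the rectangle is
\[
\bigl(1-v'-\kappa\chi_0\,(v_1'-v')\bigr)y ,
\]
which is a positive multiple of $y$. The field points inwards along the short sides of the rectangle. So a trajectory with $y\ne0$ leaves the rectangle through a long side. From there it follows $Z$ away from $G$ and goes to infinity.
\end{proof}

\subsection{A model for the open book}
Represent the monodromy of $\mathcal B$ by a compactly supported map $\psi$ of $\Sigma$ with $\psi^*\beta=\beta+d\tau$, see \cite[Section 7.3]{Ge}. Composing $\psi$ with $\varphi\mapsto\varphi+g(\rho)$, for $g$ compactly supported in one end, changes the value of $\tau$ on that end by any constant we like. So we may assume that $\tau$ equals a single constant $\tau_0$ outside a compact Liouville subdomain $\Sigma_c$ that contains the support of $\psi$. Adding a constant, we also arrange that $\min\tau>\max\tau-\min\tau+4$.

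The form $\lambda_0=dt+\beta$ descends to the mapping torus
\[
\Sigma\times\R\big/(x,t+\tau(x))\sim(\psi(x),t).
\]
Put $t_1=\min\tau-1$. Let $\theta$ be a circle-valued function with $\partial_t\theta>0$ that equals $2\pi t/\tau_0$ for $0\le t\le t_1$, and also for all $t$ over $\Sigma\setminus\Sigma_c$. On the ends, $\lambda_0$ is a multiple of $\lambda_*$ with $\mu=\rho/(\rho+\tau_0/2\pi)$, and we add the binding $B$ at $\mu=1$. The resulting open book supports $\ker\lambda_0$. By Giroux's uniqueness theorem, \cite{Gi}, we may identify the resulting contact manifold with $(M,\xi)$ in such a way that $(B,\theta)$ is isotopic to $\mathcal B$. Write $\lambda=e^h\lambda_0$ on $M\setminus B$.

By the choice of $\tau$, the box $N=\Sigma_c\times[t_1-1,\max\tau+1]$ embeds in $M$. It contains every point over $\Sigma_c$ that does not lie in $\Sigma_c\times[1,t_1-1]$.

\subsection{Making the conformal factor constant on $N$}
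It suffices to prove the lemma for the pull-back of $\lambda$ by a contactomorphism isotopic to the identity. We claim that we can make $h$ constant on $N$ in this way.

Put $\lambda_s=e^{sh}\lambda_0$, with Reeb field $R_s$, and $G_1=G\times\{t_1\}$. Take $S$ from Lemma~\ref{lem:slow}. By \eqref{eq:conformal}, if $\epsilon$ is small then the surface $P=\{t=t_1+S\}$ is transverse to all $R_s$, $0\le s\le1$, near $G_1$. Near $G_1$ solve
\[
R_s(K_s)=-h,\qquad K_s|_P=0 ,
\]
and let $X_s$ be the contact vector field with $\lambda_s(X_s)=K_s$. Then $\mathcal L_{X_s}\lambda_s=-h\lambda_s$. Along $P$, the field $X_s$ is $-h$ times the Liouville field of $\lambda_s|_P$, so its flow preserves $G_1$. Cutting off $K_s$, we obtain a contact isotopy whose time-one map pulls $\lambda$ back to $\lambda_0$ near $G_1$.

Next, the vector field $Z+(t-t_1)\partial_t$ expands $\lambda_0$. Its backward flow maps $N$ into itself, and eventually into any given neighborhood of $G_1$. Cutting off its contact Hamiltonian outside $N$ gives a second contact isotopy. The composition of the two pulls $\lambda$ back to a constant multiple of $\lambda_0$ on $N$, as claimed.

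\subsection{Slowing down the other pages}
Apply Lemma~\ref{lem:slow} again, with $\epsilon$ small compared with the derivative of the new function $h$ along $G\times[0,t_1]$. Let $\kappa:[0,t_1]\to[0,1]$ vanish near the endpoints and equal $1$ on $[1,t_1-1]$. For $0\le c\le t_1$, replace the page $\{t=c\}$ by the graph $\{t=c+\kappa(c)S\}$. For small $S$ this is an isotopy of the open book, and we keep the name $\theta$ for its projection. The form $\lambda_0$ restricts to $\beta+\kappa(c)\,dS$ on the new page.

Let $\Gamma$ be the union of the skeleta of all pages, for the Liouville forms induced by $\lambda_0$. It is compact and contained in $N\cup(G\times[1,t_1-1])$. On $N$, the field $R$ is a positive multiple of $\partial_t$, so $R(\theta)>0$. On $G\times[1,t_1-1]$ we have $R(\theta)>0$ by \eqref{eq:conformal}. This proves (2).

For (1), extend $\varphi$ to $M\setminus(B\cup\Gamma)$ so that it is invariant under the Liouville flows of the pages. Extend $\rho$ so that it grows like $e^{\mathrm{time}}$ along these flows. Then $(\rho,\varphi,\theta)\in(0,\infty)\times S^1\times S^1$ are coordinates around each binding component, and $\lambda_0=a\,d\theta+\rho\,d\varphi$ for some function $a$. Comparing $\lambda_0\wedge d\lambda_0$ with $d\theta\wedge d\lambda_0$ gives $a-\rho\,\partial_\rho a=1/R_0(\theta)$. The right-hand side is bounded below by a positive constant, and
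\[
\partial_\rho(a/\rho)=-\frac{1}{\rho^2R_0(\theta)} .
\]
Since $a=\tau_0/2\pi$ for large $\rho$, the map $\rho\mapsto a/\rho$ is a decreasing diffeomorphism of $(0,\infty)$ for each $(\varphi,\theta)$. So we may replace $\rho$ by the coordinate $\mu=\rho/(a+\rho)\in(0,1)$. Then $\lambda_0=(a+\rho)\lambda_*$, which proves (1).

\end{document}
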